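# Cartan's Theorems A and B beyond the approximation property, and a separable counterexample to the Levi problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cartan's Theorems A and B for cohesive sheaves on pseudoconvex sets are known in separable Banach spaces with the bounded approximation property. We prove them for a strictly larger class, which contains every separable UMD space. We also show that they cannot be extended to all separable spaces. There is a separable reflexive space in which Theorem B fails on a convex set and the Levi problem has a negative answer.

## 1. Introduction

All Banach spaces are complex. An open set $\Omega\subset X$ is *pseudoconvex* if its intersections with finite dimensional subspaces are. Equivalently, $-\log\operatorname{dist}(\cdot,X\setminus\Omega)$ is plurisubharmonic (psh) [M, §37].

We use the terminology of Lempert [L, §§2–5]. A *plain* sheaf is the sheaf $\mathcal O^E$ of holomorphic germs with values in a Banach space $E$. A *complete resolution* of an analytic sheaf $\mathcal A$ is a sequence of analytic homomorphisms
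$$\cdots\to\mathcal F_2\to\mathcal F_1\to\mathcal A\to0,\qquad \mathcal F_k\text{ plain},\tag{1}$$
that becomes exact under $\Gamma(U,\mathbf{Hom}(\mathcal E,\cdot))$ for every pseudoconvex $U$ and plain $\mathcal E$. The sheaf is *cohesive* if it has complete resolutions locally. Sheaves of sections of locally trivial holomorphic Banach bundles, called *Banach bundles* below, are cohesive.

For a cohesive sheaf $\mathcal A$ over a pseudoconvex $\Omega\subset X$, consider the statements:

- **(A)** $\mathcal A$ has a complete resolution over $\Omega$.
- **(B)** $H^q(\Omega,\mathcal A)=0$ for $q\ge1$.

**Previous results.** Lempert [L] proved (A) and (B) when $X$ has an unconditional basis; see also Lempert–Patyi [LP]. Patyi [P1, P2] extended them to spaces with a Schauder basis and to separable spaces with the bounded approximation property (BAP). To my knowledge this is the best previous result. Whether the theorem holds in all separable spaces is left open in [L].

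The Levi problem asks whether pseudoconvex domains are domains of holomorphy. The answer is yes in spaces with a basis (Gruman–Kiselman [GK]) and in separable spaces with BAP (Noverraz [N]). Josefson [J] gave a nonseparable counterexample. To my knowledge the general separable case has remained open.

**New results.** Recall that $X$ is *UMD* exactly when the Riesz projection is bounded on $L^2(\mathbb T;X)$ (Burkholder, Bourgain; see [HNVW, Ch. 5]).

**Theorem 1.** *Let $X$ be a separable UMD space. More generally, let $X$ be a complemented subspace of $X_1\oplus X_2$, where $X_1$ is separable UMD and $X_2$ is separable with BAP. Then (A) and (B) hold for every cohesive sheaf over every pseudoconvex $\Omega\subset X$. Moreover, every such $\Omega$ is the domain of existence of a holomorphic function.*

This contains Patyi's theorem. It also covers all closed subspaces and quotients of $L^p[0,1]$, $1<p<\infty$. For $p\ne2$, some of these fail even the approximation property [D, S].

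**Theorem 2.** *There is a separable reflexive Banach space $X$ such that:*

*(a) $H^1(U,\mathcal O)\neq0$ for some bounded, convex, balanced open set $U\subset X$;*

*(b) $H^1(X,L)\ne0$ for some holomorphic Hilbert bundle $L$ over the whole space;*

*(c) there is a pseudoconvex domain in $X$ all of whose holomorphic functions extend to one strictly larger domain.*

For Theorem 1 we replace finite rank operators by holomorphic families of analytic functionals. The exhaustion scheme follows [L2], and the passage from bundles to cohesive sheaves follows [L]. The proof of Theorem 2, in §§7–8, is independent of the rest.

## 2. The averaging property

**Definition.** An *average* on $X$ consists of a finite dimensional subspace $Y$, a continuous seminorm $p$ on $X$, and linear functionals $\Lambda_x$, $x\in X$, on the polynomials on $Y$. Writing
$$C(x,\varepsilon)=\{y\in Y:\|y-x\|<p(x)+\varepsilon\},$$
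we require:

1. $\Lambda_x1=1$, and $x\mapsto\Lambda_xf$ is entire for every polynomial $f$.
2. For all $\varepsilon,R>0$ there is $A$ such that $|\Lambda_xf|\le A\sup_{C(x,\varepsilon)}|f|$ for all $f$ and all $\|x\|\le R$.

In particular $C(x,\varepsilon)\neq\emptyset$, so $\operatorname{dist}(x,Y)\le p(x)$. We say that $X$ has the *averaging property* if it has averages $(Y_n,p_n,\Lambda^n)$ with $p_n\to0$ pointwise. No control of the constants $A$ is required. Such a space is separable.

A separable space with BAP has this property. Take finite rank operators $T_n\to\mathrm{id}$ pointwise, and put $\Lambda^n_xf=f(T_nx)$ and $p_n(x)=\|x-T_nx\|$.

The property is invariant under isomorphism. It passes to direct sums, using $\Lambda_x\otimes\Lambda'_{x'}$ and $p(x)+p'(x')$. It passes to the range of a bounded projection $P$, using $PY$, the seminorm $\|P\|p$, and $f\mapsto\Lambda_x(f\circ P)$.

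We use the Oka–Weil theorem in the following form. Let $D\subset\mathbb C^N$ be pseudoconvex and $K$ a compact sublevel set of a continuous psh function on $D$. Then Banach-valued functions holomorphic near $K$ are uniform limits on $K$ of functions holomorphic on $D$. This is [H, 4.3.2, 4.3.4], together with the density of $\mathcal O(V)\otimes E$ in $\mathcal O(V;E)$ for open $V\subset\mathbb C^N$.

By Hahn–Banach, condition 2 also holds for $E$-valued polynomials. If $f:C(x,\varepsilon)\to E$ is holomorphic, polynomial approximation on the convex set $C(x,\varepsilon/2)$ therefore defines $\Lambda_xf\in E$. This extension is independent of the choices and commutes with bounded linear operators. It satisfies condition 2, with a new constant.

**Lemma 3.** *If $g(x,y)$ is $E$-valued and holomorphic near $\{x_0\}\times\overline{C(x_0,\varepsilon)}$, then $x\mapsto\Lambda_xg(x,\cdot)$ is holomorphic near $x_0$.*

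*Proof.* For a small ball $V$ about $x_0$, $g$ is bounded on $V\times C(x_0,\varepsilon)$. It thus defines a holomorphic map $C(x_0,\varepsilon)\to H^\infty(V;E)$. Approximate this map uniformly on $C(x_0,\varepsilon/2)$ by polynomials $g_k$. The functions $\Lambda_xg_k(x,\cdot)$ are holomorphic. They converge uniformly near $x_0$, where $C(x,\varepsilon/4)\subset C(x_0,\varepsilon/2)$. ∎

## 3. Averages on UMD spaces

We need three classical results.

- **Poletsky [Po].** If $h$ is upper semicontinuous on $\mathbb C^N$, the infimum of the boundary means of $h$ over closed analytic discs centred at $w$ is a psh function of $w$, or is identically $-\infty$.
- **Ohsawa–Takegoshi [OT].** Let $\psi$ be psh on $\mathbb C^N$. A holomorphic $f$ on $\{w_1=0\}$ with $\int|f|^2e^{-\psi}<\infty$ has an entire extension $F$ with $\int|F|^2e^{-\psi}(1+|w_1|^2)^{-2}<\infty$.
- **Ehrenpreis–Martineau [H, 4.5.3].** Let $Y$ be a finite dimensional normed space and $s,\varepsilon>0$. If $G$ is entire on $Y^*$ and $|G(\eta)|\le e^{s\|\eta\|}$, then for all polynomials $f$ on $Y$,
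$$|f(\partial_\eta)G(0)|\le A\sup_{\|y\|<s+\varepsilon}|f(y)|.\tag{2}$$
By the uniform boundedness principle, $A$ can be taken independent of $G$.

**Proposition 4.** *Suppose the projection $\Pi$ onto negative frequencies has norm $\beta<\infty$ on $L^2(\mathbb T;X)$. Then every finite dimensional $Y\subset X$ carries an average with $p=(2\beta+1)\operatorname{dist}(\cdot,Y)$. Hence separable UMD spaces have the averaging property.*

*Proof.* Choose a finite dimensional quotient $T:X\to Z$, with the quotient norm, such that $\|Ty\|\ge\|y\|/2$ on $Y$. Then $\|\Pi\|\le\beta$ on $L^2(\mathbb T;Z)$. Until the last paragraph, identify $Y$ with $TY$ and give it the norm of $Z$. On $Y^*\times Z$ define the upper semicontinuous function
$$h(\eta,z)=\inf_{y\in Y}\big(\operatorname{Re}\eta(y)+\beta\|\eta\|\,\|z-y\|\big).$$

We claim that $h$ has nonnegative boundary mean on every analytic disc $(\eta,z)$ with $\eta(0)=0$. Let $y:\mathbb T\to Y$ be bounded and measurable. Let $g$ be an outer function with
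$$|g|^2=\frac{\|\eta\|+\varepsilon}{\|z-y\|+\varepsilon}\quad\text{on }\mathbb T.$$
Then $\eta/g$ has only positive frequencies, and $\Pi(gy)=\Pi(g(y-z))$. Consequently
$$\Big|\int\eta(y)\Big|=\Big|\int(\eta/g)\big(\Pi(gy)\big)\Big|\le\beta\|\eta/g\|_2\|g(y-z)\|_2\le\beta\int(\|\eta\|+\varepsilon)(\|z-y\|+\varepsilon).$$
Let $\varepsilon\to0$. This proves the claim when the infimum defining $h$ is restricted to a finite subset of $Y$. Monotone convergence along a dense sequence in $Y$ gives the claim itself.

By Poletsky's theorem there is a psh function $\varphi\le h$ with $\varphi(0,z)=0$ for all $z$. Starting with the weight $2\varphi+(\dim Z+1)\log(1+|z|^2)$, apply Ohsawa–Takegoshi once for each coordinate of $\eta$. We obtain an entire $F$ with $F(0,z)=1$ and, for some $k$,
$$\int|F|^2e^{-2\varphi}(1+\|\eta\|+\|z\|)^{-k}<\infty.$$

Let $\|x\|\le R$. Let $y_0\in Y$ be a point nearest to $x$ in $X$, and put $d=\|x-y_0\|_X$. Apply the submean inequality on the product of the $\varepsilon$-balls about $\eta$ and $Tx$, and bound $\varphi$ by taking $y=y_0$ in $h$. This gives
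$$|e^{-\eta(y_0)}F(\eta,Tx)|\le A_{R,\varepsilon}\exp\big((\beta d+(\beta+1)\varepsilon)\|\eta\|\big).$$

Define $\Lambda_xf=f(\partial_\eta)F(\eta,Tx)|_{\eta=0}$. Condition 1 is clear. Apply (2), rounding the exponent up to a multiple of $\varepsilon$ so that only finitely many values of $s$ occur. We get
$$|\Lambda_xf|\le A'_{R,\varepsilon}\sup\{|f(y)|:\|T(y-y_0)\|<\beta d+(\beta+3)\varepsilon\}.$$
These $y$ satisfy $\|y-x\|_X<(2\beta+1)d+(2\beta+6)\varepsilon$, which gives condition 2. ∎

It therefore suffices to prove Theorem 1 for spaces with the averaging property.

## 4. Plurisubharmonic domination

Patyi [P1, Theorem 1.3] proved that any locally bounded real function on a separable Banach space is dominated by the norm of a Banach-valued entire function. We deduce the next lemma. In [P2] it is proved when $X$ has a basis or $\Omega$ is convex.

**Lemma 5.** *Let $X$ be any separable Banach space and $\Omega\subset X$ pseudoconvex.*

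*(i) Every locally bounded $u:\Omega\to\mathbb R$ has a continuous psh majorant.*

*(ii) Given an open cover of $\Omega$, there is a $1$-Lipschitz function $r\geq 0$ on $X$, positive exactly on $\Omega$, such that $-\log r$ is psh on $\Omega$ and each ball $B(a,r(a))$, $a\in\Omega$, lies in a member of the cover.*

*Proof.* (i) Put $\rho(x)=\max(\|x\|,-\log\operatorname{dist}(x,X\setminus\Omega))$. For each integer $N\ge0$, the set $\{\rho\le N+1\}$ is bounded and closed in $X$. Extending $e^u$ from this set by zero, we obtain an entire $h$ with $\|h\|\ge e^u$ on the set.

Let $h=\sum_{k\ge0}h_k$ be the homogeneous expansion at $0$. By Cauchy's estimates, there is $A>0$ with $2^{k+1}\|h_k\|\le e^{A(k+1)}$ on $\{\rho\le N+1\}$ for all $k$. Define
$$v_N=\max\Big(0,\ \sup_k\big[\log(2^{k+1}\|h_k\|)+A(k+1)(\rho-N)\big]\Big).$$
For any $x_0$ and $R$, the function $h$ is bounded near the compact disc $\{\lambda x_0:|\lambda|\le R\}$. So $\|h_k\|=O(R^{-k})$ uniformly near $x_0$. Hence locally only finitely many terms in the supremum are positive, and $v_N$ is continuous and psh.

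We have $v_N=0$ where $\rho\le N-1$, and $v_N\ge u$ where $N\le\rho\le N+1$. The locally finite sum $\sum v_N$ is the required majorant.

(ii) Choose a continuous $u$ such that each $B(a,e^{-u(a)})$ lies in a member of the cover. Let $v\ge u$ be continuous and psh. Let $r(x)$ be the distance, in $X\oplus_1\mathbb C$, from $(x,0)$ to the complement of the pseudoconvex set $\{(x,\lambda)\in\Omega\times\mathbb C:|\lambda|<e^{-v(x)}\}$. ∎

## 5. Vanishing for Banach bundles

**Proposition 6.** *If $X$ has the averaging property, $\Omega\subset X$ is pseudoconvex, and $L\to\Omega$ is a Banach bundle, then $H^q(\Omega,L)=0$ for $q\ge1$.*

We use (A) and (B) for Banach bundles over finite dimensional pseudoconvex sets. This case goes back to Bungart and Leiterer [Le] and is contained in [L, Theorem 2]. By (A), sections over pseudoconvex subsets lift to a trivial bundle, so Oka–Weil approximation applies to them.

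*Proof.* **Step 1: setup.** Using a partition of unity, give $L$ a fibre norm that is locally uniformly equivalent to a constant norm in local trivializations.

Fix a class in $H^q(\Omega,L)$. It is represented by a Čech cocycle each of whose components is bounded. To see this, start with a locally finite cover and shrink it. Then refine by small neighbourhoods on which the finitely many relevant components are bounded.

By Lemma 5 we may take this cocycle $c$ on a cover by balls $B_a=B(a,r(a))$, $a\in\Omega$. We may also assume that each $L|B_a$ has a trivialization in which the norm is uniformly equivalent to a constant one. Each transition function is then bounded. Put $B'_a=B(a,r(a)/2)$.

Replacing $p_n$ by $\sup_{m\ge n}p_m$, assume that the $p_n$ decrease. By Banach–Steinhaus, the functions
$$\tau_n(x)=p_n(x)+(1+\|x\|)/n$$
have a common Lipschitz constant $\kappa\ge1$. They decrease to $0$. Each is a seminorm evaluated at $(x,1)$, so $\log\tau_n$ is psh. Hence
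$$U_n=\{x\in\Omega:\tau_n(x)<r(x)/10\}\tag{3}$$
are bounded pseudoconvex sets increasing to $\Omega$.

**Step 2: a bundle over a finite dimensional base.** The pseudoconvex set
$$D_n=\{(y,\lambda)\in Y_n\times\mathbb C:|\lambda|<r(y)\}$$
is the union of the convex sets
$$D_{n,a}=\{(y,\lambda)\in Y_n\times\mathbb C:\|y-a\|+|\lambda|<r(a)\},\qquad a\in\Omega.$$
Let $B$ be the open unit ball of $X$. Let $L^\sharp_{(y,\lambda)}$ be the Banach space of bounded holomorphic sections $B\ni w\mapsto s(w)\in L_{y+\lambda w}$.

For a bounded holomorphic Banach-valued function $f$, Cauchy's estimates show that $(y,\lambda)\mapsto f(y+\lambda\,\cdot)$ is holomorphic into $H^\infty(B)$, on any open set where it is defined. Applied to the transition functions, this makes $L^\sharp$ a Banach bundle over $D_n$, trivial on each $D_{n,a}$. Likewise a bounded local section $f$ of $L$ gives a holomorphic section $f^\sharp(y,\lambda)=f(y+\lambda\,\cdot)$ of $L^\sharp$.

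**Step 3: returning to $L$.** For $x\in U_n$ put
$$K_n(x)=\{(y,\lambda)\in Y_n\times\mathbb C:\|y-x\|\le\tau_n(x),\ |\lambda|\le2\tau_n(x)\}.$$
If $x\in U_n\cap B'_a$, then $r(x)\le3r(a)/2$, so
$$K_n(x)\subset\{\|y-a\|+|\lambda|\le0.95\,r(a)\}\Subset D_{n,a}.\tag{4}$$
For a section $b$ of $L^\sharp$ holomorphic near $K_n(x)$, define
$$b^\flat(x)=\Lambda^n_x\left[y\mapsto\frac1{2\pi i}\int_{|\lambda|=2\tau_n(x)}b(y,\lambda)\Big(\frac{x-y}{\lambda}\Big)\frac{d\lambda}\lambda\right].$$
The integrand lies in the single fibre $L_x$. The bracket is holomorphic in $y$ on $C(x,1/n)$, so $b^\flat(x)\in L_x$ is defined.

For $x$ near a given $x_0$, Cauchy's theorem lets us fix the circle at $|\lambda|=2\tau_n(x_0)$. Lemma 3 then shows that $b^\flat$ is holomorphic. The operation is linear, commutes with restriction, and satisfies
$$(f^\sharp)^\flat=f,\qquad \|b^\flat(x)\|\le A_n\sup_{K_n(x)}\|b\|.\tag{5}$$
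The first identity holds because for $b=f^\sharp$ the bracket is the constant $f(x)$.

The convex cover $(D_{n,a})$ is a Leray cover for $L^\sharp$, and $H^q(D_n,L^\sharp)=0$. Thus $c^\sharp=\delta b$ for a cochain $b$ on this cover. By (4) and (5), $g^n=b^\flat$ is a cochain on $(U_n\cap B'_a)$, each component of which is bounded, and
$$\delta g^n=c.\tag{6}$$

**Step 4: approximation.** Call a holomorphic section over $U_n$ *tame* if it is bounded on each $U_n\cap B'_a$. Put
$$t=\frac1{20\kappa},\qquad U'_n=\Big\{x:\tau_n(x)<\frac{t\,r(x)}{4(\kappa+3)}\Big\}.$$
The open sets $U'_n\subset U_n$ also increase to $\Omega$. We claim that every tame section $f$ over $U_n$ is a uniform limit on $U'_n$ of tame sections over $U_{n+1}$.

Consider
$$D'=\{(y,\lambda)\in D_{n+1}:\tau_n(y)+|\lambda|<t\,r(y)\},$$
$$K'=\{(y,\lambda)\in D_{n+1}:\tau_n(y)+|\lambda|\le t\,r(y)/2\}.$$
These are sublevel sets of the psh function $\log(\tau_n(y)+|\lambda|)-\log r(y)$. Since $r$ may be taken bounded (replace it by $\min(r,1)$ in Step 1), $K'$ is compact.

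If $(y,\lambda)\in D'$ and $x\in y+\lambda B$, then $\tau_n(x)<r(y)/20$ and $r(x)\ge r(y)/2$. So $x\in U_n$. Also $|\lambda|<r(y)/20$, so tameness makes $f^\sharp$ holomorphic on $D'$. Approximate it uniformly on $K'$ by sections $b$ over $D_{n+1}$.

If $x\in U'_n$ and $(y,\lambda)\in K_{n+1}(x)$, then
$$\tau_n(y)+|\lambda|\le(\kappa+3)\tau_n(x)<t\,r(x)/4\le t\,r(y)/2.$$
Thus $K_{n+1}(x)\subset K'$. By (4) and (5), the sections $b^\flat$ are tame over $U_{n+1}$ and approximate $f$ uniformly on $U'_n$.

**Step 5: conclusion.** Let $q=1$. By (6), the differences $g_a^{n+1}-g_a^n$ form a tame section over $U_n$. Using Step 4, successively subtract tame sections from the $g^{n+1}$ so that these differences have norm below $2^{-n}$ on $U'_n$. Then $g_a^n$ converges locally uniformly on $B'_a$, and the limit satisfies $\delta g=c$.

Let $q\ge2$. By induction on $q$, $H^{q-1}(U_n,L)=0$. Represent the class by a closed global section $\alpha$ in a flabby resolution. By (6), $\alpha=d\beta_n$ on $U_n$. Then $\beta_{n+1}-\beta_n=d\gamma_n$ on $U_n$. Extend $\gamma_n$ by flabbiness and subtract $d\gamma_n$ from $\beta_{n+1}$. Doing this successively makes the $\beta_n$ compatible, so $\alpha$ is exact. ∎

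## 6. Proof of Theorem 1

Let $X$ have the averaging property. Then so does $X\oplus\mathbb C$. We use two results of [L] that need no hypothesis on $X$.

- **[L, 4.5].** If two sheaves in a short completely exact sequence over a pseudoconvex set have complete resolutions, so does the third.
- **[L, 6.4].** Let $\mathfrak O\subset\mathfrak P$ be bases of a paracompact space, closed under finite intersections. Suppose that, for any open cover of $P\in\mathfrak P$, the set $P$ is the union of an increasing sequence in $\mathfrak P$, each term covered by finitely many members of the cover. Let $\cdots\to\mathcal A_1\to\mathcal A_0\to0$ be exact on sections over members of $\mathfrak O$, with $\mathcal A_k$ acyclic on members of $\mathfrak P$ for $k\ge1$. Then over members of $\mathfrak P$ it is exact on sections and $\mathcal A_0$ is acyclic.

The next lemma is the argument of [L, §§7–8], with Lemma 5 and Proposition 6 as its inputs.

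**Lemma 7.** *Let $\mathcal A$ be an analytic sheaf over a pseudoconvex $\Omega\subset X$.*

*(i) Suppose a sequence (1) is exact under all $\Gamma(U,\mathbf{Hom}(\mathcal E,\cdot))$, for $U$ in a basis of pseudoconvex sets closed under finite intersections. Then it is a complete resolution, and $H^q(\Omega,\mathcal A)=0$ for $q\ge1$.*

*(ii) Suppose $\Omega$ is the union of two pseudoconvex sets, or of an increasing sequence of them, over each of which $\mathcal A$ has a complete resolution. Then $\mathcal A$ has one over $\Omega$.*

*Proof.* (i) Apply [L, 6.4] with $\mathfrak P$ the family of pseudoconvex subsets. Plain sheaves are acyclic on them by Proposition 6. For the exhaustion condition, pass to a countable subcover. By Lemma 5, dominate the index of the first member containing $x$ by a psh function, and take its sublevel sets.

(ii) Call the sets $\Omega_i$, and let $\alpha_i:\mathcal O^{E_i}\to\mathcal A|\Omega_i$ be the last maps of the resolutions. Regard them as defined on $\mathcal O^F$, where $F$ is the $\ell^\infty$-sum of the $E_i$.

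On $\Omega_i\cap\Omega_{i+1}$, each of $\alpha_i,\alpha_{i+1}$ factors through the other. The triangular matrices of [L, 8.3] then give holomorphic maps $\epsilon_i:(\Omega_i\cap\Omega_{i+1})\times\mathbb C\to GL(F)$ with
$$\epsilon_i(\cdot,0)=\mathrm{id},\qquad \alpha_{i+1}=\alpha_i\,\epsilon_i(\cdot,1).$$
These maps and their products define a Banach bundle over $\Omega\times\mathbb C$ that is trivial over $\Omega\times\{0\}$.

The obstruction to a holomorphic connection lies in $H^1$ of the bundle of endomorphism-valued $1$-forms. It vanishes by Proposition 6. Parallel transport shows that the bundle is also trivial over $\Omega\times\{1\}$. So, after composition with automorphisms of $\mathcal O^F|\Omega_i$, the $\alpha_i$ glue to a map $\alpha:\mathcal O^F\to\mathcal A$.

By [L, 4.5], $\operatorname{Ker}\alpha$ has a complete resolution over each $\Omega_i$. Iterating gives a sequence (1) that is completely exact over each $\Omega_i$. Now apply (i). ∎

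**Statements (A) and (B).** Let $\mathcal A$ be cohesive. By Lemma 5 choose $r\le1$ so that $\mathcal A$ has a complete resolution over every $B(a,r(a))$. Define $U_n$ by (3).

Choose a linear contraction $T:X\to\ell_\infty^m$ with $\|Ty\|\ge\|y\|/2$ on $Y_n$. Let $x,x'\in U_n$ satisfy $\|Tx-Tx'\|<1/(2n)$. Since $1/n<r(x)/10$,
$$\|x-x'\|\le2\|Tx-Tx'\|+3p_n(x)+3p_n(x')<0.7\,r(x)+0.3\|x-x'\|.$$
Hence $x'\in B(x,r(x))$. So $\mathcal A$ has a complete resolution over $U_n\cap T^{-1}P$ for every open box $P\subset\mathbb R^{2m}$ of diameter less than $1/(2n)$.

Any bounded box is reduced to such boxes by finitely many splittings into two overlapping boxes. Since $T(U_n)$ is bounded, Lemma 7(ii) gives a complete resolution over $U_n$, and then over $\Omega$. Lemma 7(i) gives (B).

**Domains of existence.** In any Banach space, the Koszul complex of a point is a sequence (1) ending in the ideal sheaf of that point. It is exact on sections over convex open sets, with arbitrary Banach coefficients [L, 10.2]. By Lemma 7(i), ideal sheaves of closed discrete sets are therefore cohesive. By (B), arbitrary values can be interpolated on such sets.

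Assume $\Omega\ne X$ and let $d$ be the boundary distance. Let $(a_i)$ repeat each point of a countable dense subset of $\Omega$ infinitely often. Choose distinct $s_i\in B(a_i,d(a_i))$ with $d(s_i)<1/i$, and $f\in\mathcal O(\Omega)$ with $f(s_i)=i$. Then $f$ is unbounded on every $B(a_i,d(a_i))$, so it cannot be continued across any boundary point. ∎

## 7. Two measures with the same moments

Theorem 2 rests on the following construction.

**Proposition 8.** *There are a separable reflexive space $X_0$, a continuous quadratic form $Q$ on it, a separating sequence $(\xi_k)\subset X_0^*$, and probability measures $\mu^\pm$ on compact sets $K^\pm\subset X_0$, such that:*

*(i) $Q=1$ on $K^+\cup K^-$;*

*(ii) each $\xi_k$ vanishes on $K^+$ or on $K^-$;*

*(iii) $\int G\,d\mu^+=\int G\,d\mu^-$ for every continuous holomorphic polynomial $G$ on $X_0$.*

The cancellation between consecutive levels is inspired by the constructions of Enflo [E] and Davie [D]. Part (iii) uses Lindeberg's replacement method. All brackets $[\cdot,\cdot]$ below are complex bilinear and symmetric.

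### 7.1. The building block

For $j\ge1$ put $m=4^j$, $d=d_j=2m+1$, and
$$A_j=\{0,2,4,\dots,2^{m+1}-2\}^m,\qquad |A_j|=2^{16^j}.$$
For $a\in A_j$ let $\theta_a=(1,2,4,\dots,2^m,a_1,\dots,a_m)\in\mathbb Z^d$. For $a\ne b$ there are vectors
$$\gamma_{ab}=-\gamma_{ba}\in\{0,\pm1\}^d\quad\text{with}\quad\gamma_{ab}\cdot\theta_a>0.$$
Indeed, for each unordered pair choose a coordinate where they differ, say $a_i>b_i$. Write $a_i-1=\sum_{l=0}^mc_l2^l$ in binary. Take $\gamma_{ab}=(-c_0,\dots,-c_m,\mathbf e_i)$, where $\mathbf e_i$ is the $i$th unit vector of $\mathbb Z^m$. Then $\gamma_{ab}\cdot\theta_a=1$ and $\gamma_{ab}\cdot\theta_b<0$.

Let $H_j$ have basis $e_0$ and $e_{ab}$, $a\ne b$. Put $[e_0,e_0]=[e_{ab},e_{ba}]=1$, and let all other brackets of basis vectors vanish. Fix $*\in A_j$. For $x\in\mathbb T^d$ define
$$f_a(x)=\sum_{b\ne a}x^{\gamma_{ab}}e_{ab},\qquad v(x)=e_0+f_*(x),\qquad w_a(x)=f_a(x)-v(x)\quad(a\neq *).$$
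By the choice of the $\gamma_{ab}$,
$$\zeta\mapsto f_a(\zeta^{\theta_a}x)\text{ is a polynomial in }\zeta\text{ without constant term.}\tag{7}$$
Moreover $[f_a(x),f_b(x')]$ equals $(x/x')^{\gamma_{ab}}$ if $a\ne b$, and $0$ if $a=b$. In particular, all brackets among the vectors $v$ and $w_a$ have modulus at most $4$.

Partition each circle into $7\cdot2^jd$ equal arcs, and call products of these arcs *cells*. If $x,x'$ lie in the same cell, then $|(x/x')^{\gamma_{ab}}-1|\le2^{-j}$. In that case
$$\begin{aligned}[v(x),v(x')]&=1,\\ [v(x),w_a(x')]&=O(2^{-j}),\\ [w_a(x),w_b(x')]&=-\delta_{ab}+O(2^{-j}).\end{aligned}\tag{8}$$

### 7.2. Configurations

Let $T_j$ be the set of the $2^j$ odd multiples of $2^{-j-1}$ in $(0,1)$. Its elements are the *nodes of level $j$*. We use only levels $j\ge j_0$, where $j_0$ is a large constant. Put $N_j=64^j$.

A *configuration* $\omega$ consists of a sign $\sigma=\pm$ and, for each node $t\in T_j$, a symbol
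$$\omega_t=(x_t,l_t,\epsilon_t)\in\mathbb T^{d_j}\times\{1,\dots,N_j\}\times\{\pm1\}.$$
Let $\hat\omega_t$ be obtained by replacing $x_t$ with its cell. It has $\exp O(j4^j)$ possible values. For $t\in T_j$ and $i\in\{j,j+1\}$, define the *history*
$$h_t^i(\omega)=\big(\sigma,\ (\hat\omega_s:\ s<t,\ \operatorname{level}(s)\le i)\big).$$
It has at most $\exp(Cj8^j)$ possible values, with $C$ absolute. If $j_0$ is large, we can therefore make the following two choices for every $t\in T_j$.

1. Choose an injection of the possible values of $h_t^{j+1}$ into $A_j\setminus\{*\}$. Write $a_t(\omega)$ for the image of $h_t^{j+1}(\omega)$.
2. For each possible value $h$ of $h_t^j$, choose an orthonormal basis $(u_{h,l})_l$ of $\mathbb R^{N_j}$, so that $|u_{h,l}\cdot u_{h',l'}|\le2^{-j}$ whenever $h\ne h'$.

For the second choice, take independent uniformly random bases. The standard spherical cap estimate bounds the probability of failure by
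$$2N_j^2\exp(2Cj8^j)\exp(-N_j4^{-j}/2)<1.$$
Put $u_t(\omega)=\epsilon_t\,u_{h_t^j(\omega),\,l_t}$.

Let $E_j=\bigoplus_{t\in T_j}H_j\otimes\mathbb C^{N_j}$. Give each summand the product of $[\cdot,\cdot]$ and the bilinear dot product. Declare different summands, including those of different levels, orthogonal. In the summand $t\in T_j$ define
$$V_t=2^{-j/2}v(x_t)\otimes u_t,\qquad W_t=2^{-j/2}w_{a_t}(x_t)\otimes u_t,$$
$$F_t=V_t+W_t=2^{-j/2}f_{a_t}(x_t)\otimes u_t.$$
For an interval $I\subset(0,1)$, possibly a single point, set
$$Z_j(I,\omega)=\sum_{t\in T_{j-1}\cap I}W_t+\sum_{t\in T_j\cap I}V_t,$$
omitting the first sum when $j=j_0$.

**Lemma 9.** *The bracket $[Z_j(I,\omega),Z_k(I',\omega')]$ vanishes if $|j-k|>1$. It is always $O(2^{-(j+k)/2})$, uniformly in the intervals and configurations.*

*Proof.* The first assertion follows from orthogonality. For the second, use primes for objects belonging to $\omega'$.

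Put $s_j=0$ if $\sigma\ne\sigma'$. Otherwise let $s_j$ be the first node $s$ of level at most $j$ with $\hat\omega_s\ne\hat\omega'_s$, or $1$ if there is none. Then $s_{j+1}\le s_j$. For $t\in T_j$ there are three cases.

- If $t<s_j$, then $u_t=u'_t$ and $x_t,x'_t$ lie in the same cell. Also $a_t=a'_t$ exactly when $t\le s_{j+1}$.
- If $t>s_j$, then $|u_t\cdot u'_t|\le2^{-j}$.
- At most one node equals $s_j$. It contributes $O(2^{-j})$ to each sum below.

Let $J=I\cap I'$. The nodes of $T_j$ have spacing $2^{-j}$. Summing over $t\in T_j\cap J$ and using (8), we obtain
$$\begin{aligned}\sum[V_t,V'_t]&=|J\cap(0,s_j)|+O(2^{-j}),\\ \sum[W_t,W'_t]&=-|J\cap(0,s_{j+1})|+O(2^{-j}),\\ \sum[V_t,W'_t]&=O(2^{-j}).\end{aligned}$$
The third sum is $[Z_j,Z'_{j+1}]$. For $j>j_0$, the bracket $[Z_j,Z'_j]$ is the first sum at level $j$ plus the second at level $j-1$, and their main terms cancel. The case $j=k=j_0$ is absorbed in the constant. ∎

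### 7.3. The space, and properties (i) and (ii)

The vectors $2^{j/2}Z_j(I,\omega)$, for all $I$ and $\omega$, form a bounded set in a finite dimensional space. Let $S_j$ be their span, normed so that its unit ball is their closed absolutely convex hull. Put
$$S=\Big(\bigoplus_jS_j\Big)_{\ell^2},\qquad \pi:S\to\prod_jE_j,\qquad \pi(z)=\sum_jz_j.$$
Each coordinate of $\pi(z)$ involves at most two terms, so $\ker\pi$ is closed. Let $X_0=\pi(S)$ with the quotient norm. It is separable and reflexive, and $\|Z_j(I,\omega)\|\le2^{-j/2}$. Let $(\xi_k)$ enumerate the coordinate functionals for the standard bases of the $E_j$. They are continuous and separate points.

By Lemma 9, the symmetric form $\sum_{j,k}[z_j,z'_k]$ is bounded on $S\times S$. It equals $\sum_k[\pi(z),z'_k]$, so it vanishes when $z\in\ker\pi$. It therefore descends to $X_0$. Let $Q$ be the associated quadratic form. For finite sums $x=\sum z_j$ we have $Q(x)=[x,x]$.

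Define
$$M_L(I)=\sum_{j\le L}Z_j(I,\omega)=\sum_{\substack{t\in I\\ \operatorname{level}(t)<L}}F_t+\sum_{t\in I\cap T_L}V_t.\tag{9}$$
Then $\|M_L(I)\|<3$. The maps $M_L=M_L((0,1))$ converge uniformly in $\omega$ to a map $M$, and each has bounded finite dimensional range. So the closure $K^\sigma$ of the set of values of $M$ on configurations of sign $\sigma$ is compact.

For fixed $\sigma$, choose the symbols $\omega_t$ independently and uniformly. Let $\mu^\sigma$ be the law of $M$.

We have $[F_t,F_t]=0$, and $[V_t,V_t]=2^{-L}$ for $t\in T_L$. Hence $Q(M_L)=1$, which proves (i).

The component of $M$ in the summand $t$ is $F_t$. It involves only the basis vectors $e_{ab}$ with $a=a_t$. Since $a_t$ determines $\sigma$, (ii) follows.

### 7.4. Property (iii)

Fix $k$. Let $\mathcal P$ be the Banach space of continuous polynomials of degree at most $k$ on $X_0$, with the supremum norm on the unit ball. Constants below depend only on $k$.

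Fix $L$ and $\sigma$. List the nodes of level at most $L$ as $t_1<\dots<t_n$. Let $\Sigma_i=M_L((0,t_i])$ and $\Sigma_0=0$. By (9), $\Sigma_i$ is measurable for the $\sigma$-field $\mathfrak F_i$ generated by $\omega_{t_1},\dots,\omega_{t_i}$. We define operators $R_i$ on $\mathcal P$. Write $t=t_i$.

*Suppose $t$ has level less than $L$.* The increment $\Sigma_i-\Sigma_{i-1}$ is $F_t$, and both histories at $t$ are $\mathfrak F_{i-1}$-measurable. The law of $x_t$ is invariant under $x\mapsto\zeta^{\theta_a}x$ for $|\zeta|=1$. So (7) and the mean value property give
$$\mathbb E[G(\Sigma_i)\mid\mathfrak F_{i-1}]=G(\Sigma_{i-1}).$$
Put $R_i=\mathrm{id}$.

*Suppose $t$ has level $L$.* The increment is $V_t=Z_L(\{t\},\omega)$, of norm at most $2^{-L/2}$. Its conditional mean is zero because of the sign $\epsilon_t$. After reordering tensor factors, its conditional second moment is
$$2^{-L}\,\mathbb E[v\otimes v]\otimes\frac1{N_L}\sum_lu_{h,l}\otimes u_{h,l}.$$
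The last sum is the same for every real orthonormal basis. So this tensor depends neither on the past nor on $\sigma$. Hence
$$(R_iG)(x)=G(x)+\tfrac12\,\mathbb E\big[d^2G(x)(V_t,V_t)\mid\mathfrak F_{i-1}\big]$$
defines a nonrandom operator, independent of $\sigma$, with $\|R_i\|\le1+C2^{-L}$. Taylor's formula gives
$$|\mathbb EG(\Sigma_i)-\mathbb E(R_iG)(\Sigma_{i-1})|\le C2^{-3L/2}\|G\|.$$

There are $2^L$ nodes of the second kind. Thus all products $R_{i+1}\cdots R_n$ have norm at most $e^C$. Applying the one-step estimates to $R_{i+1}\cdots R_nG$ and summing over $i$ gives
$$|\mathbb EG(M_L)-(R_1\cdots R_nG)(0)|\le Ce^C2^{-L/2}\|G\|.$$
The term $(R_1\cdots R_nG)(0)$ is independent of $\sigma$. Letting $L\to\infty$ proves (iii), and with it Proposition 8. ∎

## 8. Proof of Theorem 2

We take $X=X_0\oplus\mathbb C^2$.

Let $U\subset X_0$ be a balanced open set containing $K^+\cup K^-$. Taylor series at $0$ converge uniformly on compact subsets of $U$. So Proposition 8(iii) defines a functional on $\mathcal O(U)$ by
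$$\phi(f)=\int f\,d\mu^+=\int f\,d\mu^-.$$
Since $X_0$ is reflexive, the $\xi_k$ span a dense subspace of $X_0^*$. Parts (i) and (ii) therefore give, for all $f\in\mathcal O(U)$ and $\xi\in X_0^*$,
$$\phi(1)=1,\qquad\phi((1-Q)f)=0,\qquad\phi(\xi f)=0.\tag{10}$$

**(a)** Let $C$ be the closed absolutely convex hull of $K^+\cup K^-$, which is compact. Choose $\delta>0$ with $|Q|<1$ on $B(0,3\delta)$, and put $U=C+B(0,\delta)$.

Choose finitely many norm one functionals $\ell$ with $\max_\ell|\ell(c)|>\|c\|-\delta$ on $C$. A point of $U$ in their common kernel has norm less than $3\delta$. Let $\ell_1,\dots,\ell_n$ be a basis of their span, and put
$$U_i=U\cap\{\ell_1=\dots=\ell_i=0\},\qquad U_0=U.$$

Suppose $H^1(U_i,\mathcal O)=0$ for all $i<n$. By the exact sequence of a hyperplane, each restriction $\mathcal O(U_i)\to\mathcal O(U_{i+1})$ is onto, with kernel generated by $\ell_{i+1}$. Thus $\mathcal O(U)\to\mathcal O(U_n)$ is onto, with kernel generated by $\ell_1,\dots,\ell_n$. Extending $1/(1-Q)$ from $U_n$, we obtain
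$$1=(1-Q)g_0+\sum_{i=1}^n\ell_ig_i,\qquad g_i\in\mathcal O(U).$$
This contradicts (10).

So $H^1(U_i,\mathcal O)\ne0$ for some $i$. The product of $U_i$ with the unit polydisc in $\mathbb C^{i+2}$ is linearly isomorphic to a bounded convex balanced open subset of $X$. It retracts holomorphically onto $U_i$, so its first cohomology is nonzero.

**(b)** For sufficiently small $c_k>0$, the map
$$F=(F_0,F_1,\dots)=(1-Q,\ c_1\xi_1,\ c_2\xi_2,\dots):X_0\to\ell^2$$
is entire and nowhere zero. The spaces $L_x=\{g\in\ell^2:\sum g_kF_k(x)=0\}$ form a holomorphic Hilbert bundle, and $0\to L\to\mathcal O^{\ell^2}\to\mathcal O\to0$ is exact.

If $H^1(X_0,L)=0$, there is an entire $g:X_0\to\ell^2$ with $\sum g_kF_k=1$. By dominated convergence we may apply $\phi$ term by term, contradicting (10). Finally, pull $L$ back to $X$, which retracts onto $X_0$.

**(c)** In $X'=X_0\oplus\mathbb C$, with points $z=(x,\zeta)$, consider the compact set
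$$K=\bigcup_{\sigma=\pm}\{(\zeta x,\zeta):\ x\in K^\sigma,\ |\zeta|=1,\ \sigma\operatorname{Im}\zeta\ge0\}.$$
Let $\widehat K$ be its hull with respect to all continuous polynomials.

*The origin belongs to $\widehat K$.* For a polynomial $P$, the function
$$\psi(\zeta)=\int P(\zeta x,\zeta)\,d\mu^\sigma(x)$$
is a polynomial independent of $\sigma$. Using $\mu^+$ on the upper half circle and $\mu^-$ on the lower, we get $|\psi|\le\sup_K|P|$ on $\mathbb T$. Since $\psi(0)=P(0)$, the claim follows. By Taylor expansion and translation, every entire function $a$ on $X'$ satisfies
$$|a(z)|\le\sup_{z+K}|a|.\tag{11}$$

*No point $(x_0,\zeta_0)$ with $0<|\zeta_0|<1$ belongs to $\widehat K$.* If $x_0=0$, use the polynomial $Q(x)-\zeta^2$, which vanishes on $K$. Otherwise choose $k$ with $\xi_k(x_0)\ne0$. The functional $\xi_k$ vanishes on one of the two pieces of $K$. The other piece lies over a closed half circle. Runge's theorem gives a polynomial $g$ with $g(\zeta_0)=1$ and $|g|<1/2$ on that half circle. For large $N$, the polynomial $\xi_k(x)g(\zeta)^N$ separates the point from $K$.

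*A psh function separates $0$ from $K$.* Let $C'$ be the closed convex hull of $K$, and let $A=\{z:1/3\le|\zeta|\le2/3\}$. By compactness, there are finitely many polynomials $P_i$ with $\sup_K|P_i|<1$ and $\max_i|P_i|>1$ on $C'\cap A$. For small $\delta>0$, the last inequality persists on $A\cap\{\operatorname{dist}(\cdot,C')\le\delta\}$. Hence the continuous psh function
$$\rho=\max\big(\max_i|P_i|,\ \delta^{-1}\operatorname{dist}(\cdot,C')\big)-1$$
is negative on $K$ and positive on $A$. The formulas
$$u=\rho\ \text{ on }\{|\zeta|>1/3\},\qquad u=\max(\rho,0)\ \text{ on }\{|\zeta|<2/3\}$$
agree on the overlap. They define a continuous psh function on $X'$ that is negative on $K$ and nonnegative near $0$.

*The domain.* The Hartogs domain
$$\Omega=\{(z,\lambda)\in X'\oplus\mathbb C:\ |\lambda|e^{u(z)}<1\}\subset X$$
is connected and pseudoconvex. Choose $c>1$ and a ball $V$ about $0$ in $X'$ such that $u\ge0$ on $V$ and $ce^u<1$ on $K+V$.

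Every $f\in\mathcal O(\Omega)$ has a Hartogs expansion $\sum a_k(z)\lambda^k$ with entire coefficients. For $z_0\in V$, the function $f$ is bounded near the compact set $(z_0+K)\times\{|\lambda|\le c\}\subset\Omega$. Cauchy's estimates and (11) give $|a_k(z)|=O(c^{-k})$ uniformly for $z$ near $z_0$.

Thus the series converges locally uniformly on $W=V\times\{|\lambda|<c\}$, and it agrees with $f$ on $W\cap\Omega$. Since $u\ge0$ on $V$, we have $W\not\subset\Omega$. So every holomorphic function on $\Omega$ extends to the strictly larger domain $\Omega\cup W$. ∎
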